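# The optimal nonclassical Berry–Esseen inequality for balls and quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider two normalized sums of $n$ i.i.d. isotropic vectors in $\mathbb R^p$ whose summands have equal moments up to order $K-1$, where $K\ge4$. Under a bound on directional $K$-th moments, we show that their worst-case distance over Euclidean balls, and over all quadrics, has order $\min\{1,\;n^{-1/2}+p^{K/4}n^{1-K/2}\}$. For $K\ge5$ the dimension may therefore far exceed the sample size. No Gaussian component or spectral condition is needed. We deduce a dimension-free Gaussian approximation and the rate $\sqrt{p/n}$ for Efron's bootstrap over all balls.

## 1. Results

Let $S_n=n^{-1/2}\sum_{i\le n}X_i$ and $T_n=n^{-1/2}\sum_{i\le n}Y_i$, where $X_i$ and $Y_i$ are independent copies of $X,Y\in\mathbb R^p$. Put
$$\Delta(S,T)=\sup_{\deg Q\le2}|\mathbb P(Q(S)\le0)-\mathbb P(Q(T)\le0)|,$$
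where $Q$ ranges over real polynomials. Let $\Delta_{\rm ball}\le\Delta$ be the corresponding supremum over Euclidean balls with arbitrary centres.

The distance $\Delta$ is affine invariant, so we assume that $X,Y$ are *isotropic* (mean zero, identity covariance). Bounds for $\Delta$ then apply to balls under every nonsingular covariance. With $A$ ranging over symmetric matrices, define
$$\beta_K=\sup_{|u|=1}\mathbb E|\langle u,X\rangle|^K,\qquad \mu_K=\mathbb E|X|^K,\qquad \gamma_K=\sup_{\|A\|_F=1}\mathbb E|\langle AX,X\rangle-\operatorname{tr}A|^{K/2},\qquad \nu=\gamma_4 .$$
For a pair $X,Y$, each symbol denotes the larger of the two values. Throughout, $Z$ and $G$ are standard Gaussian vectors.

### Best previous results

Zhilova [Z20, Theorem 2.1] assumed that moments agree up to order $K-1$ and that $Y$ has an independent additive component $N(0,\Sigma_z)$. She proved
$$\Delta_{\rm ball}(S_n,T_n)\le C_K\big(\|\Sigma_z^{-1/2}\|^K\mu_K\big)^{1/(K-2)}n^{-1/2}. \tag{0}$$
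Since $\mu_K\ge p^{K/2}$, this bound tends to zero only if $p=o(n^{1-2/K})$. The other relevant results are as follows.

* For Gaussian approximation, the bounds $C\mu_3/\sqrt n$ [B] and $C\sqrt{\mu_4/n}$ ([Z22]; see also [FK]) for balls now hold for all convex sets [L, Z26a].
* Zhilova [Z26b] proved the Gaussian bound $C\sqrt{M_4/n}$ over all ellipsoids, where $M_4=\sup_{A\succeq0,\|A\|_F=1}\mathbb E\langle AX,X\rangle^2\ge p$. For bounded $\beta_4$ this gives the sharp Gaussian rate $\sqrt{p/n}$. She also obtained $O(n^{-1/2})$ for independent coordinates.
* Naumov, Samsonov, Spokoiny and Ulyanov [NSSU] treated Gaussian approximation on *centred* balls under bounded $\beta_4$ and spectral conditions. Their sharp rate is $p/n$ in the isotropic case.
* Cattaneo, Masini and Underwood [CMU] constructed couplings under moment matching. Under coordinatewise moment bounds, their Euclidean coupling error has order $pn^{-1/2+1/K}$.

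Under directional moment bounds alone, none of these results is informative when $p\ge n$.

### New results

**Theorem 1.** Let $K\ge4$ be an integer. Let $X,Y$ be isotropic, with finite $K$-th moments and equal mixed moments up to order $K-1$. Then
$$\Delta(S_n,T_n)\le C_K\left[\frac{\beta_K^{1/(K-2)}}{\sqrt n}+\frac{\gamma_K+\beta_K(\nu/n)^{K/2}}{n^{K/2-1}}\right]. \tag{1}$$
In particular,
$$\Delta(S_n,T_n)\le C_K\left[\frac{\beta_K^{1/(K-2)}}{\sqrt n}+\frac{\min\{\beta_Kp^{K/4},\,\mu_K\}}{n^{K/2-1}}\right]. \tag{2}$$

**Theorem 2 (optimality).** For each $K\ge4$ there are $c_K,b_K>0$ with the following property. For all $n,p\ge1$ and $\bar\beta\ge b_K$, some pair as in Theorem 1 has $\beta_K\le\bar\beta$ and
$$\Delta_{\rm ball}(S_n,T_n)\ge c_K\min\left\{1,\ \frac{\bar\beta^{1/(K-2)}}{\sqrt n}+\frac{\bar\beta\,p^{K/4}}{n^{K/2-1}}\right\}.$$

The worst-case order is thus determined simultaneously in $n$, $p$ and the moment bound. This improves on earlier work in three ways.

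1. Since $\beta_K\le\mu_K$, (2) implies (0) for $K\ge4$, for all quadrics and without the Gaussian component. The quantity $\mu_K^{1/(K-2)}/\sqrt n$ now enters to the power $K-2$.
2. For bounded $\beta_K$, the distance tends to zero when $p=o(n^{2-4/K})$. This is the square of the range in (0). The distance is $O(n^{-1/2})$ when $p\le n^{2-6/K}$; for example, five matching moments give $O(n^{-1/2})$ at $p=n$.
3. For $K=4$ and bounded $\beta_4$, the rate is $n^{-1/2}+p/n$, whereas [Z26b] and the triangle inequality give $\sqrt{p/n}$.

**Theorem 3.** For isotropic $X$ and an absolute constant $C$,
$$\Delta(S_n,Z)\le C\sqrt{(1+\nu)/n}.$$

We have $\nu\le M_4$, and unlike $M_4$, the quantity $\nu$ need not grow with $p$. It is bounded for independent coordinates with bounded fourth moments. It is at most $4C_P$ if $X$ satisfies a Poincaré inequality with constant $C_P$.

**Theorem 4 (bootstrap).** Let $X$ have mean zero and any nonsingular covariance $\Sigma$. Assume $\mathbb Ee^{\langle u,\Sigma^{-1/2}X\rangle}\le e^{\kappa^2|u|^2/2}$ for all $u$. Let $S_n^*=n^{-1/2}\sum_i(X_i^*-\bar X)$ be Efron's bootstrap sum. For every $x\ge1$, with probability at least $1-C_\kappa e^{-x}$,
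$$\sup_{D\text{ ball}}|\mathbb P(S_n\in D)-\mathbb P^*(S_n^*\in D)|\le C_\kappa\sqrt{px/n}.$$

Earlier bootstrap bounds are $(p^{K/(K-2)}/n)^{1/2}$ under additional assumptions [Z20], $p/\sqrt n$ [Z22], and $n^{-1/8}+(p/n)^{1/6}$ for centred balls with $\Sigma=I$ [FK].

**Scope.** We treat i.i.d. summands and do not compute constants, whereas [Z26b] allows unequal laws and has explicit constants. For centred balls and small $p$, the bound of [NSSU] is smaller than ours. By Theorem 2, the term $n^{-1/2}$ is unavoidable for arbitrary centres.

## 2. Standard tools

We use Rosenthal's inequality in Hilbert space [P]. For independent centred vectors $U_i$ and $h\ge2$,
$$\Big\|\sum U_i\Big\|_{L^h}\le C_h\Big[\Big(\sum\mathbb E|U_i|^2\Big)^{1/2}+\Big(\sum\mathbb E|U_i|^h\Big)^{1/h}\Big].$$
If $|U_i|\le a$, the last term may be replaced by $a$.

For symmetric $A$, let $|\lambda_1|\ge|\lambda_2|\ge\cdots$ be its eigenvalues, with orthonormal eigenvectors $e_j$. Put $\tau_r(A)=(\sum_{j>r}\lambda_j^2)^{1/2}$. This is the Frobenius distance from $A$ to the matrices of rank at most $r$. If $\tau_r(A)\ge1$, then
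$$\prod_j(1+t\lambda_j^2)\ge(1+t/r)^r\qquad(t\ge0). \tag{3}$$
This is clear if $\lambda_r^2\ge1/r$. Otherwise, concavity gives $\log(1+t\lambda_j^2)\ge r\lambda_j^2\log(1+t/r)$ for $j>r$, and we sum over these $j$.

We also use the identity
$$\big|\mathbb Ee^{it(\langle AZ,Z\rangle+\langle b,Z\rangle)}\big|=\prod_j(1+4t^2\lambda_j^2)^{-1/4}\exp\Big(-\frac{t^2\langle b,e_j\rangle^2}{2(1+4t^2\lambda_j^2)}\Big). \tag{4}$$
With (3) and Fourier inversion, it gives the following fact.

**(G)** If $\tau_{2j+1}(A)\ge c>0$, the distribution function of $\langle AZ,Z\rangle+\langle b,Z\rangle$ has $j$ continuous derivatives, bounded in terms of $j$ and $c$ only.

## 3. Proof of Theorem 1

We write $Q(S_n)$ as a function of a statistic $V$ of bounded dimension. The law of $V$ is shown to have a frequency gap: frequencies between a very small power of $1/\varepsilon$ and $1/\varepsilon$ are negligible, where $\varepsilon$ is the target error. The indicator of the quadric can then be replaced by a much smoother function, to which moment matching applies.

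In this section $c$, $C$ and $\lesssim$ depend only on $K$. Put $\xi=X/\sqrt n$ and $\xi'=Y/\sqrt n$. Everything proved for $\xi$ also holds for $\xi'$. Set
$$\varepsilon=\frac{C_0\beta_K^{1/(K-2)}}{\sqrt n},\qquad \rho=\frac{\gamma_K+\beta_K(\nu/n)^{K/2}}{n^{K/2-1}},\qquad \delta=\frac1{12K^2},\qquad N=\varepsilon^{-\delta},\qquad L=N^{3K}.$$
The constant $C_0=C_0(K)\ge1$ is chosen in Lemma 1. We must show that $\Delta\lesssim\varepsilon+\rho$. We may assume that $\rho\le1$ and that $\varepsilon$ is sufficiently small, so $N$ is large. Note that
$$n\ge\varepsilon^{-2},\qquad L^8\le\varepsilon^{-1/2},\qquad (L^3N)^K\le\varepsilon^{-1}. \tag{5}$$
Hölder's and Minkowski's inequalities give, for every matrix $M$ and $2\le j\le K$,
$$n\mathbb E|M\xi|^j\le(\varepsilon/C_0)^{j-2}\|M\|_F^j. \tag{6}$$

### 3.1. Splitting the quadric

Fix $Q(x)=\langle Ax,x\rangle+\langle b,x\rangle+c_0$. If $A=0$, the scalar Berry–Esseen theorem suffices, so let $A\ne0$. The following splitting is inspired by critical-index and diffuse decompositions of threshold functions [S, Ka].

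Put $r(k)=2(3k+7)/\delta$, $k_0=3$, $k_{i+1}=k_i+r(k_i)$ and $i_*=2/\delta+1$. Write $\tau_k=\tau_k(A)$. We may multiply $Q$ by any positive number.

* **Regular case:** $\tau_{k_{i+1}}>\tau_{k_i}/N$ for some $i<i_*$. Take $k=k_i$ and $r=r(k)$. Normalize so that $\tau_{k+r}=1$, and set $\eta=\varepsilon$.
* **Degenerate case:** there is no such $i$. Take $k=k_{i_*}$ and $r=r(k)$. Normalize so that $|\lambda_1|=\varepsilon^{-2}$, and set $\eta=1$. Here $\tau_3^2\le k_1\lambda_1^2+\tau_3^2/N^2$, so $\tau_3\le N|\lambda_1|$. Hence $\tau_k\le N^{1-i_*}|\lambda_1|=1$.

In both cases $k,r\lesssim1$, and $B=\sum_{j>k}\lambda_je_je_j^{\top}$ satisfies $\|B\|_F\le N$. Indices exceeding $p$ are omitted throughout. Define
$$q(x)=\langle Bx,x\rangle-\frac{\operatorname{tr}B}{n},\qquad w=n\mathbb E[q(\xi)\xi],\qquad g(x)=q(x)-\langle w,x\rangle,\qquad \sigma^2=n\mathbb Eg(\xi)^2 .$$
The vector $w$ is the same for $\xi$ and $\xi'$, because third moments agree. By construction,
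$$\mathbb Eg(\xi)=0,\qquad \mathbb E[g(\xi)\xi]=0. \tag{7}$$

Write $B=B_1+B_2$, where $B_1$ has rank at most $r$ and norm at most $N$, and $\|B_2\|_F\le1$. Apply (6) to the projection onto the range of $B_1$, and the definitions of $\gamma_K$ and $\nu$ to $B_2$. This gives
$$n\mathbb E|q(\xi)|^{K/2}\lesssim N^{K/2}\varepsilon^{K-2}+\rho,\qquad |w|^2+\sigma^2=n\mathbb Eq(\xi)^2\lesssim1+\nu/n .$$
By the definition of $\rho$ and the assumption $\rho\le1$,
$$n\mathbb E\big(|q(\xi)|^{K/2}+|\langle w,\xi\rangle|^K\big)\lesssim\varepsilon+\rho,\qquad \sigma\lesssim1/\varepsilon. \tag{8}$$

Set $s_0=\min\{N^4,L/\sigma\}$. This number is also the same for $\xi$ and $\xi'$. Indeed, for $K\ge5$ the two values of $\sigma$ agree. For $K=4$ we have $\nu/n\le\rho\le1$, so both values are $O(1)$ and $s_0=N^4$.

Let $b'$ be the component of $b+w$ orthogonal to $e_1,\dots,e_k$, and let $e_0=b'/|b'|$. Omit the index $0$ if $b'=0$. Define
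$$\Pi x=(\langle e_j,x\rangle)_{0\le j\le k}\in\mathbb R^m,\quad m\le k+1,\qquad R(x)=\langle Bx,x\rangle-\operatorname{tr}B-\langle w,x\rangle .$$
Then $Q(x)=H(\Pi x)+R(x)$, where $H$ has the form
$$H(x)=\sum_{j=1}^k(\lambda_jx_j^2+b_jx_j)+|b'|x_0+\text{const}.$$
Moreover,
$$R\Big(\sum_{i\le n}\xi_i\Big)=\sum_{i\ne j}\langle B\xi_i,\xi_j\rangle+\sum_ig(\xi_i). \tag{9}$$
Put $V=(\Pi S_n,R(S_n))$, $V'=(\Pi T_n,R(T_n))$ and $F(x,y)=\mathbf 1\{H(x)+y\le0\}$. We must compare $\mathbb EF(V)$ with $\mathbb EF(V')$.

We use two smoothings on $\mathbb R^{m+1}$. Let $\zeta=(\zeta_x,\zeta_y)$ be independent of everything else, with a fixed Schwartz density whose Fourier transform is supported in the unit ball. Put $\zeta_\varepsilon=(\varepsilon\zeta_x,\eta\zeta_y)$.

Fix a smooth, even, compactly supported function $\chi$ equal to $1$ on $[-1,1]$. Let $\omega$ have Fourier transform $\chi(s/s_0)\prod_j\chi(u_j/L)$, so that $\|\omega\|_1\lesssim1$. For bounded Borel $f$, define
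$$f^\varepsilon(z)=\mathbb Ef(z+\zeta_\varepsilon),\qquad \bar f=f^\varepsilon*\omega .$$

### 3.2. The frequency gap

Let $\xi^\circ$ have the law of $\xi$ conditioned on $|B\xi|\le1/N$. By (6),
$$n\mathbb P(|B\xi|>1/N)\le N^8\varepsilon^2\le\varepsilon.$$
Thus conditioning all summands costs at most $\varepsilon$ in total variation. It also increases expectations of nonnegative functions by a factor of at most $2$.

If $W$ is a sum of $l\le n$ independent copies of $\xi^\circ$, it follows that $\mathbb E|BW|^2\le2N^2l/n$. Rosenthal's inequality, applied after centring, gives
$$\|BW\|_{L^h}\le C_h\big(N\sqrt{l/n}+1/N\big)\qquad(h\ge2). \tag{10}$$

**Lemma 1.** If $C_0$ is large enough, then for $|v|\le2/\varepsilon$ and $s\in\mathbb R$,
$$\big|\mathbb Ee^{i(\langle v,\xi^\circ\rangle+sg(\xi^\circ))}\big|\le\exp\Big(-\frac{c(|v|^2+s^2\sigma^2)-C(1+|s|)^K}{n}\Big).$$

*Proof.* Let $z=\langle v,\xi\rangle+sg(\xi)$. A tilde denotes the difference of two independent copies. We have
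$$1-|\mathbb Ee^{iz}|^2=\mathbb E(1-\cos\tilde z)\ge\tfrac13\mathbb E\tilde z^2\mathbf 1_{|\tilde z|\le1},$$
and $n\mathbb E\tilde z^2=2(|v|^2+s^2\sigma^2)$ by (7). Since $K\ge4$,
$$\tilde z^2\mathbf 1_{|\tilde z|>1}\le2^K\big(|\langle v-sw,\tilde\xi\rangle|^K+|s\tilde q|^{K/2}\big).$$
By (6) and (8), $n$ times the expectation of the right side is at most
$$8^K(2/C_0)^{K-2}|v|^2+C(1+|s|)^K.$$
Choose $C_0$ so that the first term is at most $|v|^2$. Finally, use $|\mathbb Ee^{iz}|\le1-\frac12(1-|\mathbb Ee^{iz}|^2)$, and note that conditioning changes the characteristic function by at most $2\varepsilon/n$. ∎

Let $S^\circ$ and $V^\circ$ be the analogues of $S_n$ and $V$ built from $\xi^\circ$, with the same $\Pi$ and $R$. Let $\varphi(u,s)$ be the characteristic function of $V^\circ$.

**Lemma 2.** Suppose $|u|\le1/\varepsilon$ and $|s|\le1/\eta$. If $|u|>L$ or $|s|>s_0$, then
$$|\varphi(u,s)|\lesssim N^{-r/2}=\varepsilon^{3k+7}.$$

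*Proof.* **Case 1: $|s|\ge N^4$.** This occurs only in the regular case, so $\tau_r(B)=1$. Write $S^\circ=W+W'$, where $W$ contains $l=\lceil nN^{-4}\rceil$ summands. Cauchy–Schwarz, as in Götze's symmetrization inequality [Go], gives
$$|\varphi(u,s)|^2\le\mathbb E\,\Big|\mathbb E\big[e^{2is\langle B\tilde W,W'\rangle}\,\big|\,\tilde W\big]\Big| .$$
When $N^{-3}\le|B\tilde W|\le1$, the vector $v=2sB\tilde W$ satisfies $2N\le|v|\le2/\varepsilon$. The inner expectation is then $O(e^{-cN^2})$, by Lemma 1 with its parameter $s$ equal to $0$.

By (10), $\mathbb P(|B\tilde W|>1)\lesssim N^{-r}$. For the lower tail, Lemma 1 gives
$$\begin{aligned}\mathbb P(|B\tilde W|<N^{-3})&\le2\mathbb Ee^{-N^6|B\tilde W|^2/2}=2\mathbb E_G\big|\mathbb E_{\xi^\circ}e^{iN^3\langle BG,\xi^\circ\rangle}\big|^{2l}\\&\lesssim\mathbb Ee^{-cN^2|BG|^2}+\mathbb P(N^3|BG|>1/\varepsilon).\end{aligned}$$
The first term equals $\prod_{j>k}(1+2cN^2\lambda_j^2)^{-1/2}$, which is $O(N^{-r})$ by (3). The second is $O((N^4\varepsilon)^r)=O(N^{-r})$ by Markov's inequality.

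**Case 2: $|s|<N^4$.** Now $|u|>L$ or $|s|\sigma>L$. Choose disjoint index sets $J_1,\dots,J_r$ of size $l=\lceil nN^{-6}\rceil$, and put
$$U_a=\sum_{i\ne j\in J_a}\langle B\xi_i^\circ,\xi_j^\circ\rangle.$$
These variables are independent. Since $\mathbb EU_a^2\le4N^2l^2/n^2$, we have $\mathbb E|sU_a|\le4/N$.

Write the phase $\langle u,\Pi S^\circ\rangle+sR(S^\circ)$ as $\Psi+s\sum_aU_a$, and expand
$$\varphi(u,s)=\mathbb E\Big[e^{i\Psi}\prod_{a=1}^r\big(1+(e^{isU_a}-1)\big)\Big].$$
The term containing all $r$ factors $e^{isU_a}-1$ is $O(N^{-r})$.

Every other term has the factor $1$ for some block $J_a$. Condition on the summands outside that block, and call their sum $W$. The other factors become bounded constants. By (9),
$$\Psi=\text{const}+\sum_{i\in J_a}\big(\langle v,\xi_i^\circ\rangle+sg(\xi_i^\circ)\big),\qquad v=\Pi^{\top}u+2sBW .$$
By (10), $|BW|\le N^2$ outside an event of probability $O(N^{-r})$. When this holds, $\big||v|-|u|\big|\le2N^6$. Hence $|v|\le2/\varepsilon$ and $|v|^2+s^2\sigma^2\ge L^2/4$. Lemma 1 bounds the conditional expectation by
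$$C\exp\big(-N^{-6}(cL^2-CN^{4K})\big)\lesssim e^{-N}.\qquad∎$$

**Lemma 3.** For Borel $f$ with $|f|\le1$, we have $|\mathbb Ef^\varepsilon(V)-\mathbb E\bar f(V)|\lesssim\varepsilon$.

*Proof.* Replace $V$ by $V^\circ$, at cost $O(\varepsilon)$. The difference becomes $\int fh$, where $h=h_0-h_0*\omega$ and $h_0$ is the density of $V^\circ+\zeta_\varepsilon$.

The transform $\hat h$ vanishes outside the region covered by Lemma 2. That region has volume $O(\varepsilon^{-(m+1)})$, and $m+1\le k+2$. Fourier inversion therefore gives
$$\int_{|z|\le\varepsilon^{-2}}|h|\lesssim\varepsilon^{3k+7-3(m+1)}\le\varepsilon .$$
By (8) and (9), $\mathbb E|V^\circ|^2\lesssim N^2+\sigma^2\lesssim\varepsilon^{-2}$. Also $1/s_0\lesssim1/\varepsilon$. Hence $\int|z|^2|h|\lesssim\varepsilon^{-2}$, and the integral of $|h|$ over $|z|>\varepsilon^{-2}$ is $O(\varepsilon^2)$. ∎

### 3.3. A rough Gaussian comparison

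Call a smooth function $f$ *admissible* if
$$|\partial_x^\alpha\partial_y^jf|\lesssim L^{|\alpha|}s_0^{\,j}\qquad(|\alpha|\le K,\ j\le K).$$
The function $\bar F$ is admissible. So is $L^{-2}\partial_y^j\bar F$ for $j\le K$, because $s_0^K\le L^2$.

For at most $n$ independent pairs $(h_i,t_i)\in\mathbb R^p\times\mathbb R$, define
$$\mathcal V=\Big(\Pi\sum_ih_i,\ \sum_{i\ne j}\langle Bh_i,h_j\rangle+\sum_it_i\Big).$$
The pairs $(\xi_i,g(\xi_i))$ give $V$. Below, each $h_i$ is distributed as $\xi$, $\xi'$ or $G/\sqrt n$.

We use Lindeberg's replacement method. If one pair is fixed at $(h,t)$, the conditional expectation of $f(\mathcal V)$ is
$$\Phi(h,t)=\mathbb Ef\big(\Pi(W+h),\ y+2\langle W,Bh\rangle+t\big). \tag{11}$$
Here $W$ is the sum of the other $h_i$, and $(\Pi W,y)$ is the statistic $\mathcal V$ of the other pairs.

Put $\|h\|=|\Pi h|+|Bh|$, and let $D_h$ denote differentiation of the first argument in direction $h$. Rosenthal's inequality and (6) give $\mathbb E|\langle W,Bh\rangle|^K\lesssim|Bh|^K$. So for admissible $f$, at every point,
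$$|D_h^a\partial_t^j\Phi|\lesssim(L\|h\|)^as_0^{\,j}\qquad(a,j\le K). \tag{12}$$

**Lemma 4.** Let $\mathcal V$ be built from $n'\in\{n-1,n\}$ pairs $(h_i,g(h_i))$, where each $h_i$ is distributed as $\xi$ or $\xi'$. Let $Z'=\sqrt{n'/n}\,Z$. For admissible $f$,
$$|\mathbb Ef(\mathcal V)|\le\sup_{t\in\mathbb R}\big|\mathbb Ef(\Pi Z',\langle BZ',Z'\rangle+t)\big|+CL^{-2}.$$

*Proof.* Replace the pairs one at a time by $(G_i/\sqrt n,g(h_i))$, where the $G_i$ are independent of everything else. Put $z_1=L\|h\|$ and $z_2=s_0|t|$. By (12) and the inequality $\min(z_2,z_2^2)\le z_2^{3/2}$,
$$\Phi(h,t)=\Phi(0,t)+\big(D_h+tD_h\partial_t+\tfrac12D_h^2\big)\Phi(0,0)+O\big(z_1^3+z_1^2z_2+z_1z_2^{3/2}\big).$$
By (7), the explicit terms have equal expectations for the old and new pair. For either pair,
$$n\mathbb Ez_1^j\lesssim(LN)^j\varepsilon^{j-2}\quad(j=3,4),\qquad n\mathbb Ez_2^2\le L^2.$$
By Hölder's inequality and (5), the total error is $O(L^6\varepsilon^{1/2})=O(L^{-2})$.

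After all replacements, the off-diagonal sum is $\langle BZ',Z'\rangle-n^{-1}\sum_i\langle BG_i,G_i\rangle$, with $Z'=n^{-1/2}\sum_iG_i$. The second term has variance at most $2N^2/n$. Replacing it by its mean costs $O(s_0N\varepsilon)=O(L^{-2})$. Finally, condition on $\sum_ig(h_i)$, which is independent of $Z'$. ∎

### 3.4. The boundary layer

Although Lemma 4 is rough, it yields a sharp boundary estimate, because the smoothed indicator of a thin layer is itself small.

**Lemma 5.** $|\mathbb EF(V)-\mathbb EF^\varepsilon(V)|\lesssim\varepsilon$.

*Proof.* Define
$$d(x)=\eta+\sum_j\big(\varepsilon|\partial_jH(x)|+\varepsilon^2|\partial_j^2H|\big),\qquad \Gamma_a=\{(x,y):|H(x)+y|\le a\,d(x)\}.$$
Translation by $\zeta_\varepsilon$ changes $H(x)+y$ by at most $(1+|\zeta|)^2d(x)$. Thus $F(V)\ne F(V+\zeta_\varepsilon)$ implies $V\in\Gamma_{(1+|\zeta|)^2}$. It suffices to prove $\mathbb P(V\in\Gamma_a)\lesssim a\varepsilon$ for $a\ge1$.

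On $\{|\zeta|\le1\}$ we have $d(x)\le2d(x+\varepsilon\zeta_x)$, so $\Gamma_a+\zeta_\varepsilon\subset\Gamma_{10a}$. This event has a fixed positive probability, since the density of $\zeta$ is analytic. It therefore suffices to prove
$$\mathbb P(V+\zeta_\varepsilon\in\Gamma_a)\lesssim a\varepsilon\qquad(a\ge1).$$

With $a'=(m+1)a$, the layer $\Gamma_a$ is covered by the sets
$$\Gamma^j=\{|H+y|\le a'(\varepsilon|\partial_jH|+\varepsilon^2|\partial_j^2H|)\},\qquad \Gamma^y=\{|H+y|\le a'\eta\}.$$
We omit those $j$ for which $H$ does not depend on $x_j$. In the degenerate case we also omit $\Gamma^y$, which is contained in $\Gamma^1$.

Each remaining set meets every line parallel to its own axis in measure $O(a\varepsilon)$. This is clear for $\Gamma^y$. For $\Gamma^j$, let $P$ be a nonconstant polynomial of degree at most two. At distance at least $l$ from its complex roots, $|P'|\le2|P|/l$ and $|P''|\le2|P|/l^2$. Taking $l=4a'\varepsilon$ proves the assertion.

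Let $\Gamma$ be one of these sets and $\psi=\mathbf 1_\Gamma$. Since $\omega$ is a product kernel, integrating first along the relevant axis shows that $\bar\psi/(a\varepsilon L)$ is admissible. Lemmas 3 and 4, with $\|\omega\|_1\lesssim1$, give
$$\mathbb P(V+\zeta_\varepsilon\in\Gamma)\lesssim\varepsilon+a\varepsilon/L+\sup_{z\in\mathbb R^{m+1}}\mathbb P\big((\Pi Z,\langle BZ,Z\rangle)+z\in\Gamma\big).$$
It remains to bound the last probability by $Ca\varepsilon$.

For $\Gamma^j$ with $1\le j\le k$, use the line estimate. The coordinate $\langle e_j,Z\rangle$ has bounded density and is independent of the other coordinates of $(\Pi Z,\langle BZ,Z\rangle)$.

For $\Gamma^y$ and $\Gamma^0$, the value of $H+y$ at the translated Gaussian point has the form $\langle AZ,Z\rangle+\langle b'',Z\rangle+\text{const}$. The component of $b''$ orthogonal to $e_1,\dots,e_k$ is $b'$. In the regular case this variable has bounded density by (G), which handles $\Gamma^y$.

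Finally, $\Gamma^0=\{|H+y|\le a'\varepsilon|b'|\}$. Let $\Lambda=\|B\|_{\rm op}$. Since $k\ge3$, (4) bounds the modulus of the characteristic function of the same variable by
$$(1+4t^2\Lambda^2)^{-3/4}\exp\Big(-\frac{t^2|b'|^2}{2(1+4t^2\Lambda^2)}\Big)\le(1+t^2|b'|^2/2)^{-3/4}.$$
Here we used $e^{-x}\le(1+x)^{-3/4}$. The density is therefore $O(1/|b'|)$, which handles $\Gamma^0$. ∎

### 3.5. Moment matching

By Lemmas 3 and 5, it remains to show that
$$|\mathbb E\bar F(V)-\mathbb E\bar F(V')|\lesssim\varepsilon+\rho.$$
Replace $(\xi_i,g(\xi_i))$ by $(\xi_i',g(\xi_i'))$ one pair at a time. Let $\Phi$ be as in (11), with $f=\bar F$. We claim that
$$|\partial_t^j\Phi(0,t)|\lesssim1\qquad(j\le K,\ t\in\mathbb R). \tag{13}$$

In the degenerate case $\eta=1$, so we can put the derivatives on the density of $\zeta$.

In the regular case, apply Lemma 4 to translates of $L^{-2}\partial_y^j\bar F$. This reduces (13) to bounding the derivatives of $t\mapsto\mathbb E\bar F(\Pi Z',\langle BZ',Z'\rangle+t)$. That function is a signed mixture, of bounded total variation, of functions
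$$t\mapsto\mathbb P\big(\langle AZ',Z'\rangle+\langle b'',Z'\rangle+c''+t\le0\big).$$
Since $\tau_{2K+1}(A)\ge1$, (G) proves (13).

For fixed $h$, define
$$\phi(\theta)=\Phi\big(\theta h,\ \theta^2q(h)-\theta\langle w,h\rangle\big),\qquad z=z(h)=L^3\|h\|+|q(h)|^{1/2}+|\langle w,h\rangle| .$$
Then $\phi(1)=\Phi(h,g(h))$, and $\phi^{(j)}(0)$ is a polynomial in $h$ of degree at most $j$.

By (12) and $s_0^K\le L^2$, we have $|D_h^a\partial_t^j\Phi|\lesssim z^a$ for $1\le a\le K$ and $j\le K$. Together with (13) and the chain rule, this gives $|\phi^{(j)}(0)|\lesssim z^j$.

If $z\le1$, the case $a=1$ extends (13) to all points $(\theta h,t)$ with $0\le\theta\le1$. The chain rule then gives $\sup_{[0,1]}|\phi^{(K)}|\lesssim z^K$. Consequently,
$$\Big|\phi(1)-\sum_{j<K}\phi^{(j)}(0)/j!\Big|\lesssim z^K .$$
For $z>1$ the same bound follows from $|\phi(1)|\lesssim1$ and the coefficient bounds.

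The Taylor polynomial has degree at most $K-1$ in $h$, so its expectations at $\xi$ and $\xi'$ agree. Summing over the $n$ replacements and using (5), (6) and (8),
$$|\mathbb E\bar F(V)-\mathbb E\bar F(V')|\lesssim n\mathbb E\big[z(\xi)^K+z(\xi')^K\big]\lesssim(L^3N)^K\varepsilon^{K-2}+\varepsilon+\rho\lesssim\varepsilon+\rho .$$
This proves (1).

### 3.6. Deduction of (2)

Let $\|A\|_F=1$. Then $\sum|\lambda_j|\le\sqrt p$ and $|\langle AX,X\rangle|\le|X|^2$. Minkowski's inequality gives $\gamma_K\lesssim\min\{\beta_Kp^{K/4},\mu_K\}$.

Also $\langle AX,X\rangle^2\le|AX|^2|X|^2$ and $\mathbb E|AX|^2=1$. Hence, by Hölder's inequality,
$$\nu(X)\le\big\|\mathbb E|X|^2XX^{\top}\big\|_{\rm op}\le\min\big\{p\beta_K^{2/(K-2)},\ \mu_K^{2/(K-2)}\big\}, \tag{14}$$
and likewise for $Y$.

If $\mu_K\le n^{K/2-1}$, then $\nu\le n$, so $\beta_K(\nu/n)^{K/2}\le\mu_K$. If $\beta_Kp^{K/4}\le n^{K/2-1}$, then
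$$(\nu/n)^{K/2}\le p^{K/2}(\beta_Kn^{1-K/2})^{K/(K-2)}\le p^{K/4}.$$
Thus (1) implies (2) whenever the minimum in (2) is at most $n^{K/2-1}$. Otherwise (2) is trivial. ∎

## 4. Proof of Theorem 2

It suffices to attain each of the two terms separately, capped at $1$. Lattice laws and Gaussian scale mixtures are the standard obstructions to Gaussian approximation [FK, NSSU, Z26b]. We adapt them to match $K-1$ moments.

**First term.** There is a finitely supported lattice variable $\vartheta$, depending only on $K$, with the moments of $N(0,1)$ up to order $K-1$. To construct it, perturb the $K$ Gauss–Hermite nodes to rational points and solve the Vandermonde system for the weights. For a small perturbation the weights remain positive.

Let $1\le a\le\sqrt n$, and let $D$ be an independent Bernoulli variable with mean $a^{-2}$. With independent standard normal $g_j$, take
$$X=(aD\vartheta,g_2,\dots,g_p),\qquad Y=(aDg_1,g_2,\dots,g_p).$$
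These vectors satisfy the hypotheses of Theorem 1, and $\beta_K\lesssim a^{K-2}$.

The first coordinate of $S_n$ has variance $1$ and lies in a lattice with spacing of order $a/\sqrt n$. By Chebyshev's inequality it has an atom of mass at least $ca/\sqrt n$. The first coordinate of $T_n$ has no atom larger than $(1-a^{-2})^n$. Open half-spaces are increasing unions of balls, so
$$2\Delta_{\rm ball}\ge ca/\sqrt n-(1-a^{-2})^n .$$
The subtracted term vanishes for $a=1$ and is always at most $a^2/n$. Choose
$$a=\max\big\{1,\ c_1\min(\bar\beta^{1/(K-2)},\sqrt n)\big\}$$
with $c_1$ small. For large $b_K$ we have $\beta_K\le\bar\beta$, and the first term is attained.

**Second term.** Let $J$ and $J'$ be Binomial$(K,\frac12)$ variables conditioned to be even and odd, respectively. Then
$$\mathbb Ef(J)-\mathbb Ef(J')=2^{1-K}\sum_j(-1)^j\binom Kjf(j).$$
So their moments agree up to order $K-1$ and differ at order $K$.

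Let $D$ be an independent Bernoulli variable with mean $\pi$, where
$$n\pi=c_2\min\{1,\bar\beta p^{K/4}n^{1-K/2}\}.$$
Put $U=1+nDJ/\sqrt p$ and $U'=1+nDJ'/\sqrt p$, and let $u\ge1$ be their common mean. Take
$$X=\sqrt{U/u}\;G,\qquad Y=\sqrt{U'/u}\;G.$$
These vectors are isotropic and their moments agree up to order $K-1$. Also
$$\beta_K\le C\big(1+\pi(n/\sqrt p)^{K/2}\big)\le\bar\beta$$
for small $c_2$ and large $b_K$.

The variable $u|S_n|^2$ has the law of $(1+\sum_iD_iJ_i/\sqrt p)\chi_p^2$, and similarly for $T_n$. Let $d_p$ be the Kolmogorov distance between $(1+J/\sqrt p)\chi_p^2$ and $(1+J'/\sqrt p)\chi_p^2$. Conditioning on $\sum_iD_i$ gives
$$\Delta_{\rm ball}\ge n\pi(1-\pi)^{n-1}d_p-(n\pi)^2 .$$

Each $d_p$ is positive, because the $K$-th moments differ. After subtracting $p$ and dividing by $\sqrt p$, the two laws converge as $p\to\infty$ to those of $J+\sqrt2g_1$ and $J'+\sqrt2g_1$. These limits are continuous and distinct. Hence $\inf_pd_p>0$, and a small $c_2$ gives $\Delta_{\rm ball}\ge cn\pi$. ∎

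## 5. Gaussian approximation and the bootstrap

We use a simpler splitting here. Given $Q(x)=\langle Ax,x\rangle+\langle b,x\rangle+c_0$, normalize so that $\tau_{11}(A)\in\{0,1\}$. Put $B=\sum_{j>11}\lambda_je_je_j^{\top}$; this matrix depends only on $A$. Let $P$ be the orthogonal projection onto $\operatorname{span}(e_1,\dots,e_{11},b)$, and now write $\|h\|=|Ph|+|Bh|$.

**Lemma 6.** Let $Z'\sim N(0,vI)$ with $\frac14\le v\le1$. Let $W$ be independent of $Z'$, with $\mathbb E|\langle W,u\rangle|^3\lesssim|u|^3$. Define
$$\Phi(h,t)=\mathbb P\big(Q(W+Z'+h)-\langle Bh,h\rangle+t\le0\big),$$
where only $t=0$ is considered if $B=0$. There are a vector $\ell$, a symmetric matrix $M$ and a scalar $\alpha$ such that
$$|\Phi(h,t)-\Phi(0,0)-\langle\ell,h\rangle-\langle Mh,h\rangle-\alpha t|\lesssim\|h\|^3+\|h\||t|+t^2 .$$
Moreover, $|\alpha|\lesssim1$ and the trace norm of $M$ is $O(1)$.

*Proof.* Put $h_1=Ph$ and $h_2=h-h_1$. Since $Ah_2=Bh_2$ and $\langle b,h_2\rangle=0$,
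$$Q(x+h)-\langle Bh,h\rangle=Q(x+h_1)+2\langle Bh_2,x+h_1\rangle+c_h,$$
where $c_h=\langle Bh_1,h_1\rangle-2\langle Bh,h_1\rangle$. We have $|Bh_2|\le\|h\|$ and $|c_h|\le\|h\|^2$. Shifting the Gaussian variable gives
$$\Phi(\theta h,t)=\mathbb E\Big[e^{\theta\langle h_1,Z'\rangle/v-\theta^2|h_1|^2/(2v)}\,\mathbf 1\big\{Q(W+Z')+2\theta\langle Bh_2,W+Z'\rangle+\theta^2c_h+t\le0\big\}\Big].$$

If $B=0$, the indicator does not depend on $\theta$. Otherwise, condition on $W$ and on the projection of $Z'$ onto $\operatorname{span}(h_1,Bh_2)$. The compression $A'$ of $A$ to the orthogonal complement differs from $A$ by rank at most $4$. Thus $\tau_7(A')\ge1$. By (G), the conditional distribution function of $Q(W+Z')$ has three bounded derivatives.

In either case, for $\|h\|\le1$ and $0\le\theta\le1$,
$$|\partial_\theta^a\partial_t^j\Phi(\theta h,t)|\lesssim\|h\|^a\qquad(a+j\le3).$$
The function $\Phi$ is jointly $C^3$: split $Z'$ into two independent halves, and use one to smooth in $h$ and the other for (G). Taylor's formula now proves the expansion for $\|h\|\le1$, with $|\alpha|\lesssim1$ (and $\alpha=0$ if $B=0$).

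By homogeneity, $|\langle\ell,h\rangle|\lesssim\|h\|$ and $|\langle Mh,h\rangle|\lesssim\|h\|^2$ for all $h$. The expansion for $\|h\|>1$ follows from these bounds and $0\le\Phi\le1$. Summing the bound for $M$ over an eigenbasis of $M$ bounds its trace norm by $C(\|P\|_F^2+\|B\|_F^2)\lesssim1$. ∎

### Proof of Theorem 3

We may assume $n\ge\max\{8,1+\nu\}$. Following an idea of [Z20, Z22], we first introduce a Gaussian component while preserving third moments.

The vectors $(X_1+\dots+X_8)/\sqrt8$ and $(X+G)/\sqrt2$ are isotropic. Both have third-moment tensor $8^{-1/2}\mathbb EX^{\otimes3}$. Separating diagonal and off-diagonal terms in a quadratic form shows that their parameters $\nu$ are at most $\nu(X)+4$. Also, $\beta_4\le1+\nu$ for every isotropic vector.

Write $n=8l+j$ with $0\le j<8$, and apply (1) with $K=4$ to $l$ copies of these two vectors. Adding a common independent vector does not increase $\Delta$. So at cost $O(\sqrt{(1+\nu)/n})$ we may replace $S_n$ by
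$$n^{-1/2}\Big(2\sum_{i\le l}X_i+\sum_{8l<i\le n}X_i\Big)+Z',\qquad Z'\sim N(0,(4l/n)I).$$

Replace the remaining $X_i$ by Gaussian vectors one at a time. At each step $h=aX/\sqrt n$ is exchanged for $aG/\sqrt n$, with $a\in\{1,2\}$. Apply Lemma 6 to $Q+\mathbb E\langle Bh,h\rangle$, with $t=\langle Bh,h\rangle-\mathbb E\langle Bh,h\rangle$. Its moment assumption on $W$ follows from Rosenthal's inequality.

The explicit Taylor terms have equal expectations. The error at each step is
$$O\big(\mathbb E(\|h\|^3+\|h\||t|+t^2)\big)=O\Big(\frac{\sqrt{1+\nu}}{n^{3/2}}+\frac{1+\nu}{n^2}\Big).$$
Summing over at most $n$ steps proves the theorem. ∎

### Proof of Theorem 4

Constants now depend on $\kappa$. After multiplication by $\Sigma^{-1/2}$, the vector $X$ is isotropic. Balls become quadrics with one fixed quadratic part, so the matrix $B$ above is deterministic and common to all balls. We may assume that $d=\sqrt{px/n}$ is sufficiently small.

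Let $\hat\Sigma=n^{-1}\sum_i(X_i-\bar X)(X_i-\bar X)^{\top}$. With probability at least $1-Ce^{-x}$, all of the following hold:
$$\|\hat\Sigma-I\|_{\rm op}+|\bar X|\lesssim d,\qquad |\operatorname{tr}B(\hat\Sigma-I)|\lesssim d,\qquad \frac1n\sum_i|X_i|^4\mathbf 1_{|X_i|^2>C(p+x)}\le1. \tag{15}$$

* The first bound follows from the sub-Gaussian covariance estimate [V, Theorem 4.6.1] and the tail bound $\mathbb P(|X|^2>C(p+t))\le e^{-t}$ [HKZ], which also holds for $\sqrt n\bar X$.
* The second follows from Bernstein's inequality and the bound on $|\bar X|$. The subexponential norm of $\langle BX,X\rangle$ is at most $C\sum_j|\lambda_j(B)|\le C\sqrt p$.
* The third follows from Markov's inequality. The same tail bound makes its expectation $O(p^2e^{-p-x})$.

Work on this event. Splitting the observations at $|X_i|^2=C(p+x)$ gives
$$\Big\|\frac1n\sum_i|X_i-\bar X|^2(X_i-\bar X)(X_i-\bar X)^{\top}\Big\|_{\rm op}\lesssim p+x .$$
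By (14), the standardized bootstrap summand has $\nu\lesssim p+x$, while $\nu(X)\lesssim p$. Theorem 3, applied conditionally for $S_n^*$, yields
$$\Delta(S_n^*,N(0,\hat\Sigma))+\Delta(S_n,Z)\lesssim d.$$

It remains to compare the two Gaussian laws. For $0\le\theta\le1$, let $Z_\theta\sim N(0,I+\theta(\hat\Sigma-I))$. Lemma 6 applies to $Z_\theta=W+Z'$ with $v=\frac12$. Since $\mathbb P(Q(Z_\theta+h)\le0)=\Phi(h,\langle Bh,h\rangle)$, half its Hessian at $h=0$ is $M+\alpha B$. The heat equation and (15) give
$$\Big|\frac{d}{d\theta}\mathbb P(Q(Z_\theta)\le0)\Big|=\big|\operatorname{tr}\big[(\hat\Sigma-I)(M+\alpha B)\big]\big|\lesssim\sqrt{px/n} .$$
This holds simultaneously for all balls. Integrating over $\theta$ completes the proof. ∎
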